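\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Conditioning Arbitrary Dictionaries, with Applications to\\ Blind Compressed Sensing and Locally Decodable Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A signal that is sparse in a coherent dictionary may be far shorter than the terms that make it up. We prove that for bounded sparsity this cancellation can always be removed. Fix $s$ and $\tau>0$. Every dictionary with $d$ atoms can be replaced by one with at most $d^{1+\tau+o(1)}$ unit atoms, in which each $s$-sparse signal $f$ has an exact expansion with $\exp(O((\log\log d)^{s-1}))$ terms and coefficients of Euclidean norm $O(\|f\|_2)$. There is no hypothesis on the dictionary and no dependence on its condition number. It follows that $\ell_1$-synthesis recovers such signals, to any fixed relative accuracy, from a number of measurements quasi-polynomial in $\log d$. If the signals are drawn from an arbitrary distribution, the dictionary need not be known: $d^{1+\tau+o(1)}$ examples can take its place. The same structure shows that linear locally decodable codes over the real or complex numbers, with any constant number of queries, must have superpolynomial length. It also gives nearly maximal space lower bounds for real linear data structures with a constant number of probes.
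\end{abstract}

\section{Introduction}

In compressed sensing one estimates a signal $f\in\R^n$ from data
\begin{equation}\label{eq:model}
y=Af+z,\qquad \|z\|_2\le\eps,
\end{equation}
where $A$ has $m\ll n$ rows. If $f$ is sparse in an orthonormal basis and $A$ is random, then $\ell_1$ minimization succeeds with $m$ only logarithmic in the dimension \cite{CRT,Don}. Many signals are sparse instead in a redundant dictionary $D\in\R^{n\times d}$, whose columns $D_1,\dots,D_d$ are called atoms. That is, they belong to
\[
\Sigma_s=\{Dx:\|x\|_0\le s\},
\]
where $\|x\|_0$ counts the nonzero entries of $x$. Cand\`es, Eldar, Needell and Randall \cite{CENR} observed that coherence of $D$ can make $x$ unidentifiable without making $f$ so, and they proposed the following condition on the measurements.

\begin{definition}
The matrix $A$ obeys the $D$-RIP of order $t$ with constant $\delta_t$ if
\[
(1-\delta_t)\|Dx\|_2^2\le\|ADx\|_2^2\le(1+\delta_t)\|Dx\|_2^2\qquad\text{whenever }\|x\|_0\le t.
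\]
\end{definition}

They proved that if $D$ is a tight frame and $\delta_{2s}<0.08$, then minimizing $\|D^*\tilde f\|_1$ over the signals $\tilde f$ consistent with \eqref{eq:model} gives an error of order $\eps+\|D^*f-(D^*f)_s\|_1/\sqrt s$. Here $(D^*f)_s$ keeps the $s$ largest entries of $D^*f$. As they point out, this tail need not be small for $f\in\Sigma_s$. The alternative they discuss is $\ell_1$-synthesis, which for a dictionary $B$ reads
\begin{equation}\tag{$P_B$}
\hat f=B\hat u,\qquad \hat u\in\argmin_u\|u\|_1\quad\text{subject to}\quad\|ABu-y\|_2\le\eps .
\end{equation}
This paper is about the structure of $\Sigma_s$ when nothing is assumed about $D$, and about what that structure means for $(P_B)$.

\subsection{Motivation}

Guarantees for synthesis need short coefficient vectors. With unit atoms, however, the shortest $x$ with $Dx=f$ can be arbitrarily long compared with $f$. This cancellation is a common difficulty in several problems.

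\begin{description}
\item[Coherent frames] Divided differences of neighbouring atoms in a finely oversampled frame are sparse signals with very large coefficients. Recovery results that allow coherence rely on a routine for nearly optimal projection onto $\Sigma_s$ \cite{DNW}, or on geometric quantities that depend on $D$ \cite{MBKW}.

\item[Correlated designs] For Gaussian $A$, the model \eqref{eq:model} is sparse linear regression with covariance proportional to $D^*D$, and $\|\hat f-f\|_2$ is the prediction error. A single approximate dependency among the covariates can defeat the Lasso; see \cite{KKMR}.

\item[Unknown dictionaries] Often one has examples of signals and no dictionary. Bhaskara and Tai \cite{BT} learn a somewhat larger dictionary with no incoherence or randomness assumption, but their bounds are polynomial in the largest ratio $\|x\|_2/\|Dx\|_2$.

\item[Redundant encodings] If $D^*w$ is stored in place of $w\in\R^n$, then $\Sigma_s$ is the set of linear functionals of $w$ that can be evaluated by reading $s$ stored numbers. Lower bounds for codes and data structures of this kind have to allow arbitrary coefficients \cite{DSW,DGW}.
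\end{description}

\subsection{Can cancellation be removed?}

Suppose that $D_2=D_1+\eta v$, with $v$ a unit vector and $\eta$ tiny. Then $v$ is $2$-sparse with coefficients of size $1/\eta$, and the remedy is to add $v$ to the dictionary. Applying this remedy to every support takes about $d^s$ new atoms, which is no better than exhaustive search. Kelner, Koehler, Meka and Rohatgi \cite{KKMR} ask how many atoms are really needed, even if each signal in $\Sigma_s$ is only required to correlate with one of them. For arbitrary $D$ they improve on $d^s$ by a polynomial factor, with an exponent that remains of order $s$. Chandrasekaran, Meka and Stavropoulos \cite{CMS} precondition an arbitrary known dictionary for uniformly random supports, with polynomial dependence on $s$ and a mild dependence on the condition number.

One special case is classical. Any $d$ points admit a graph with $O(d^{1+1/k})$ edges that preserves their distances up to a factor $2k-1$ \cite{ADD}. The normalized edges then express every difference $D_i-D_j$ with short coefficients. The proof uses the fact that a graph with many edges has short cycles. This does not extend to large $s$, since a family of $d^{10}$ vectors with $s$ nonzero entries each may have no short linear dependency. We shall see that a similar conclusion holds nonetheless.

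\subsection{Gaussian measurements}

Throughout, $s\ge2$, $d\ge16$ and $0<\tau\le1$. We write $C_s$ for a large constant depending only on $s$, and put
\begin{equation}\label{eq:K}
K=\exp\big((2/\tau)^{C_s}(\log\log d)^{s-1}\big).
\end{equation}
For fixed $s$ and $\tau$, this is quasi-polynomial in $\log d$. The constant $C_s$ may increase from one statement to the next, so $K$ absorbs fixed powers of itself and of $\log d$. A Gaussian matrix has independent $N(0,1/m)$ entries, and $c_0>0$ is a numerical constant. We begin with a concrete consequence of the main result, which is stated in Section~\ref{sec:general}.

\begin{theorem}\label{thm:gauss}
For every $D\in\R^{n\times d}$ there is a dictionary $B$ with at most $Kd^{1+\tau}$ atoms and the following property. Let $A$ be Gaussian with $m\ge K$ rows. With probability at least $1-2e^{-c_0m}$, for all $f\in\Sigma_s$ and all data \eqref{eq:model}, every solution of $(P_B)$ satisfies
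\[
\|\hat f-f\|_2\le3\eps+\frac{K}{\sqrt m}\,\|f\|_2 .
\]
\end{theorem}

Thus a convex program of almost linear size serves all $s$-sparse signals at once, however badly conditioned their supports may be.

\subsection{Implications}

\paragraph{Blind compressed sensing.} When the signals come from a distribution, we can take $B$ to be a list of examples. The resulting method runs in polynomial time and never sees $D$ or any coefficient vector.

\begin{theorem}\label{thm:blind}
Let $D\in\R^{n\times d}$ be arbitrary, and let $f,f_1,\dots,f_N$ be independent samples from any distribution on $\{g\in\Sigma_s:\|g\|_2\le1\}$. Put $B=[f_1\ \cdots\ f_N]$ and let $0<\delta\le1/2$. With probability at least $1-Kd^{1+\tau}\log(2N)/(\delta^2N)$, there is a vector $u$ with
\begin{equation}\label{eq:approx}
\|f-Bu\|_2\le\delta,\qquad\|u\|_1\le K^{\log(1/\delta)} .
\end{equation}
Let $A$ be an independent Gaussian matrix with $m\ge K^{\log(1/\delta)}\log(2N)$ rows. Outside a further event of probability $3e^{-c_0m}$, the program $(P_B)$ with tolerance $\eps+2\delta$ gives $\|\hat f-f\|_2\le3\eps+8\delta$.
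\end{theorem}

\paragraph{Locally decodable codes.} The encoding $w\mapsto D^*w$ is locally decodable with $s$ queries if each coordinate of $w$ can be found, with good probability, from $s$ entries of a codeword that has been corrupted in a small constant fraction of its positions. It is standard that such a code satisfies the hypothesis of the next theorem with a constant $\alpha>0$ \cite{KT,DS}.

\begin{theorem}\label{thm:ldc}
Let $D$ be a real or complex $n\times d$ matrix. Suppose that for each coordinate vector $e_i$ there are at least $\alpha d$ pairwise disjoint sets of at most $s$ columns, each containing $e_i$ in its span. Then
\[
n\le\alpha^{-1}\exp\big(C_s(\log d)^{1-1/C_s}\big).
\]
In particular, for fixed $s$ and $\alpha$, the length $d$ grows faster than every power of $n$.
\end{theorem}

For two queries the length is known to be exponential \cite{DS}. For three or more, the lower bounds we know of in the literature are polynomial. For three queries they are quadratic over every field \cite{Woo} and nearly cubic for binary codes \cite{AGKM}. Under the stronger requirement of local correction with three queries, a bound slightly above quadratic is known over the reals \cite{DSW}, and an exponential one over small fields \cite{KM}. The right side in Theorem~\ref{thm:ldc} cannot be lowered to a power of $\log d$ for all $s$, because Efremenko's construction \cite{Efr} can be carried out with complex roots of unity.

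\paragraph{Linear data structures.} Although $\Sigma_s$ is a union of about $d^s$ subspaces, it has little room for nearly orthogonal vectors.

\begin{theorem}\label{thm:pack}
If $\Sigma_s$ contains $N$ unit vectors whose pairwise inner products are at most $1/K$ in absolute value, then $N\le Kd^{1+\tau}$.
\end{theorem}

For example, put real weights on the $n=q^2$ points of the plane over a field with $q$ elements. A query asks for the total weight on the graph of a polynomial of degree at most $r$, with $r$ fixed. The $N=q^{r+1}$ normalized query vectors have inner products at most $r/q$ \cite{DeV}. Hence a linear data structure that answers each query with $s=O(1)$ probes needs $N^{1-o(1)}$ cells, nearly as many as a table of all the answers. The cell sampling bound for explicit problems gives only $n(N/n)^{\Omega(1/s)}$; see \cite{DGW}.

\subsection{The general statement}\label{sec:general}

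Our main result concerns the dictionary alone.

\begin{theorem}\label{thm:main}
For every $D\in\R^{n\times d}$ there is a matrix $B$ with at most $Kd^{1+\tau}$ columns, all of them unit vectors in the range of $D$, such that every $f\in\Sigma_s$ can be written as
\[
f=Bu,\qquad\|u\|_0\le K,\qquad\|u\|_2\le C_s\|f\|_2 .
\]
\end{theorem}

\emph{Remarks.} In particular $\|u\|_1\le K\|f\|_2$, so every nonzero $f\in\Sigma_s$ has correlation at least $1/K$ with some column of $B$. At this level of correlation, the covering number asked about in \cite{KKMR} is therefore at most $Kd^{1+\tau}$ for every covariance matrix. The example $D=I$ shows that $d/K^2$ columns may be necessary. Also, Theorem~\ref{thm:gauss} uses nothing about $A$ except the $B$-RIP; see Lemma~\ref{lem:rip}.

\subsection{Organization}

Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Section~\ref{sec:cons} derives the other four theorems. Section~\ref{sec:disc} describes the limits of the results.

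\section{Proof of the Main Result}\label{sec:proof}

We regard a family of sparse signals as a function on an index set. Its coordinates lie in a sum of $s$ subspaces, one for each position in the support. The aim is to approximate the projection onto this sum by operators that have small rank on each cell of certain partitions. This projection does not see how small the angles between the subspaces are, which is why no condition number appears.

Several ingredients have antecedents. Bounding the number of large eigenvalues by means of small-set expansion and hypercontractivity goes back to \cite{ABS,BBH}, and spectral bounds for sparse real matrices were applied to codes in \cite{BDWY,DSW}. Lemma~\ref{lem:sums} is modelled on the Efron--Stein decomposition \cite{ES} and on the connected expansions used to locate the essential spectrum of many-body Hamiltonians \cite{RS}. The weights in Lemma~\ref{lem:flat} play the part of the leverage-reducing weights of \cite{CLM}. All the lemmas are proved here.

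Let $\Omega$ be a finite nonempty set with uniform probability measure $\mu$, and consider signals
\begin{equation}\label{eq:family}
f(a)=\sum_{j=1}^s x_j(a)D_{\pi_j(a)},\qquad\|f(a)\|_2\le1,\qquad a\in\Omega .
\end{equation}
We write $[s]=\{1,\dots,s\}$, and the letter $S$ always denotes a nonempty subset of $[s]$. Given $\Omega'\subseteq\Omega$, join $a,a'\in\Omega'$ if $\pi_j(a)=\pi_j(a')$ for some $j\in S$. The connected components are called the \emph{$S$-cells} of $\Omega'$. There are at most $d$ of them, and if $S\subseteq T$ then each $T$-cell is a union of $S$-cells. Set
\[
\gamma=2^{-s-2}\tau .
\]
Below, $\KL$ is relative entropy and $\nu_c$ is the measure $\nu$ conditioned on $c$. Our first step is to pass to a part of the family in which every cell is an expander.

\begin{lemma}[Expanding cells]\label{lem:cells}
There is a probability measure $\nu$ on $\Omega$ with $\KL(\nu\|\mu)\le(\tau/2)\log d$ whose support has the following property. If $c$ is an $(S\cup S')$-cell, $X\subseteq c$ is a union of $S$-cells, and $X'\subseteq c$ is a union of $S'$-cells, then
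\begin{equation}\label{eq:expand}
\nu_c(X\cap X')\le\nu_c(X\cup X')^{1+\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
For a probability measure $\nu$ on $\Omega'\subseteq\Omega$, let $\Ent_S(\Omega',\nu)$ be the entropy of the partition of $\Omega'$ into $S$-cells. Choose a pair that maximizes
\[
\Phi(\Omega',\nu)=2\gamma\sum_S\Ent_S(\Omega',\nu)-\KL(\nu\|\mu).
\]
Shrinking $\Omega'$ refines the partitions, so we may take $\Omega'$ to be the support of $\nu$. Since $\Phi(\Omega,\mu)\ge0$, we have $\KL(\nu\|\mu)\le2^{s+1}\gamma\log d=(\tau/2)\log d$.

Let $c_S(a)$ be the $S$-cell containing $a$. The measure $\nu$ is an interior maximum on the simplex over $\Omega'$, so
\[
-2\gamma\sum_S\log\nu(c_S(a))-\log\frac{\nu(a)}{\mu(a)}
\]
is constant on $\Omega'$. Its value is its mean under $\nu$, namely $\Phi(\Omega',\nu)$. Averaging it against any other probability measure $\nu'$ on $\Omega'$ gives
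\begin{equation}\label{eq:first}
\Phi(\Omega',\nu)-\Phi(\Omega',\nu')=\KL(\nu'\|\nu)+2\gamma\sum_S\KL(\nu'_S\|\nu_S)\le2\KL(\nu'\|\nu),
\end{equation}
where the subscript $S$ denotes the induced measure on the $S$-cells.

We may assume that $X\cap X'$ is nonempty. Put $p=\nu(X\cup X')$. Let $\nu'$ agree with $\nu$ outside $X\cup X'$, and place the mass $p$ on $X\cap X'$ in proportion to $\nu$. Then
\[
\KL(\nu'\|\nu)=p\log\frac{p}{\nu(X\cap X')}.
\]
Let $\Omega''$ be the support of $\nu'$. A point of $\Omega''$ joined to $X\cap X'$ through some $j\in S\cup S'$ lies in $X$ or in $X'$, and hence in both. So $X\cap X'$ is a union of $(S\cup S')$-cells of $\Omega''$. Passing from $\Omega'$ to $\Omega''$ therefore splits off from $c$ a part of mass $p$, and no entropy decreases. Since $\nu'(c)=\nu(c)$,
\[
\Phi(\Omega'',\nu')\ge\Phi(\Omega',\nu')+2\gamma p\log\frac{\nu(c)}p .
\]
Maximality and \eqref{eq:first} give $\gamma\log(\nu(c)/p)\le\log(p/\nu(X\cap X'))$, which is \eqref{eq:expand}.
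\end{proof}

Fix this $\nu$. From now on all cells and functions live on its support. Since $\KL(\nu\|\mu)\ge\nu(G)\log(1/\mu(G))-\log2$ for every nonempty set $G$,
\begin{equation}\label{eq:transfer}
\nu(G)\ge1/2\quad\Longrightarrow\quad|G|\ge d^{-\tau}|\Omega|/4 .
\end{equation}
Let $E_S$ be the operator that averages over each $S$-cell with respect to $\nu$. Expansion makes products of these operators improve integrability.

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $W=E_{S_1}\cdots E_{S_l}$, let $c$ be an $(S_1\cup\dots\cup S_l)$-cell, and put $\beta=(\gamma/24)^l$ and $1/p=1/2+\beta$. On the probability space $(c,\nu_c)$,
\[
|\langle g,Wh\rangle|\le\beta^{-2}\|g\|_p\|h\|_p .
\]
\end{lemma}

\begin{proof}
Say that an operator has type $(\xi,\zeta)$ with constant $C\ge1$ if its norm from $L^{1/\xi}$ to $L^{1/\zeta}$ is at most $C$. One may always decrease $\xi$ or increase $\zeta$. Products of averaging operators have types $(0,0)$ and $(1,1)$ with constant one. By the Riesz--Thorin theorem, their types with a given constant form a convex set. By positivity it is enough to consider $g,h\ge0$.

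We first treat $E_SE_{S'}$ on an $(S\cup S')$-cell. Put $\beta_0=\gamma/12$, $1/p_0=1/2+\beta_0$ and $\theta=(1+\gamma)/(2+\gamma)$, so that $\theta\ge1/p_0+\beta_0$. If the sets in \eqref{eq:expand} have measures $t\le t'$, then their intersection has measure at most
\[
\min\{t,(2t')^{1+\gamma}\}\le t^\theta(2t')^{(1+\gamma)(1-\theta)}\le2(tt')^\theta .
\]
Apply this to the level sets of $E_Sg$ and $E_{S'}h$, where $\|g\|_{p_0}=\|h\|_{p_0}=1$. Markov's inequality gives
\[
\langle E_Sg,E_{S'}h\rangle\le2\Big(\int_0^\infty\min\{1,v^{-p_0\theta}\}\,dv\Big)^2=2\Big(\frac{\theta}{\theta-1/p_0}\Big)^2\le2\beta_0^{-2}.
\]
This is type $(\frac12+\beta_0,\frac12-\beta_0)$. Interpolating with $(1,1)$, we find that
\begin{equation}\label{eq:pair}
E_SE_{S'}\text{ has type }\big(\xi+2\beta_0(1-\xi),\,\xi\big)\text{ with constant }2\beta_0^{-2},\qquad\tfrac12\le\xi\le1 .
\end{equation}

Now we use induction on $l$. For $l=1$, the operator $W$ takes the mean over $c$ and the claim is clear. Otherwise write $W=E_{S_1}W'$, $U=S_2\cup\dots\cup S_l$, $\beta'=(\gamma/24)^{l-1}$ and $1/r=1/2+\beta'$. Put $g_1=E_{S_1}g$. Apply the induction hypothesis on each $U$-cell, and then the Cauchy--Schwarz and Jensen inequalities:
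\[
\langle g,Wh\rangle\le\beta'^{-2}\,\E\big[(E_Ug_1^r)^{1/r}(E_Uh^r)^{1/r}\big]\le\beta'^{-2}\,\|E_Ug_1^r\|_{2/r}^{1/r}\,\|h\|_2 .
\]
Since $g_1^r$ is constant on $S_1$-cells, we may use \eqref{eq:pair} for $E_UE_{S_1}$ with $\xi=r/2$. Here $1-\xi=r\beta'$ and $\beta_0\beta'=2\beta$. The right side is thus at most $\beta^{-2}\|g\|_q\|h\|_2$, where $1/q=1/2+4\beta$. So $W$ has type $(\frac12,\frac12-4\beta)$ with constant $\beta^{-2}$. Giving weight $2\beta$ to the type $(1,1)$ yields $(\frac12+\beta,\frac12-3\beta+8\beta^2)$, and hence $(\frac12+\beta,\frac12-\beta)$.
\end{proof}

We will work in $\cH=L^2(\nu;\R^{s+1})$. For an operator $Y$, let $r_\rho(Y)$ be the number of its singular values exceeding $\rho$. This is the least rank of an operator within distance $\rho$ of $Y$, so
\begin{equation}\label{eq:subadd}
r_{\rho+\rho'}(Y+Y')\le r_\rho(Y)+r_{\rho'}(Y').
\end{equation}
If $W$ is a scalar operator with nonnegative kernel, write $Y\prec W$ when $|Yh|\le W|h|$ pointwise for all $h$, where $|\cdot|$ is the Euclidean norm on $\R^{s+1}$. Equivalently, the matrix-valued kernel of $Y$ is bounded in norm by the kernel of $W$. This relation is preserved by products and adjoints, and it implies the Hilbert--Schmidt bound $\|Y\|_{\HS}^2\le(s+1)\|W\|_{\HS}^2$.

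\begin{lemma}[Counting singular values]\label{lem:count}
Let $W$, $c$ and $\beta$ be as in Lemma~\ref{lem:smooth}, and let $\Lambda\ge1\ge\rho>0$. If $Y$ acts on $L^2(\nu_c;\R^{s+1})$ and $Y\prec\Lambda W$, then
\[
r_\rho(Y)\le3(s+1)\Big(\frac{\Lambda}{\beta\rho}\Big)^{14\beta^{-1}\log\log d}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:smooth}, $W$ and $W^*$ map $L^2$ to $L^{2(1+\beta)}$ with norm at most $\beta^{-2}$. For $r\ge2$, Jensen's inequality gives $|Wh|^{r/2}\le W|h|^{r/2}$, and likewise for $W^*$. So both operators map $L^r$ to $L^{r(1+\beta)}$ with the same bound. Let $k=\lceil2\beta^{-1}\log\log d\rceil$ and $Z=W(W^*W)^k$. Use this gain for $k$ of the factors of $Z$, and use that the others are contractions. We get
\[
\|Zh\|_q\le\beta^{-2k}\|h\|_2,\qquad q=2(1+\beta)^k\ge2\log d .
\]
The function $Zh$ is constant on $S_1$-cells. On such a cell of $\nu_c$-measure $t$, it is therefore at most $t^{-1/q}\beta^{-2k}\|h\|_2$ in absolute value. This bounds the $L^2$ norm of the corresponding rows of the kernel of $Z$. There are at most $d$ cells, so by concavity
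\[
\|Z\|_{\HS}^2\le\beta^{-4k}\sum_{\text{cells}}t^{1-2/q}\le\beta^{-4k}d^{2/q}\le3\beta^{-4k}.
\]
Finally,
\[
\rho^{4k+2}r_\rho(Y)\le\|Y(Y^*Y)^k\|_{\HS}^2\le(s+1)\Lambda^{4k+2}\|Z\|_{\HS}^2,
\]
and $4k+2\le14\beta^{-1}\log\log d$.
\end{proof}

The next lemma is the one that deals with cancellation. It concerns arbitrary subspaces $V_j$ of a finite-dimensional Hilbert space. Let $P_U$ be the orthogonal projection onto $V_U=\sum_{j\in U}V_j$, with $P_\emptyset=0$, and define
\begin{equation}\label{eq:mobius}
\Delta_S=\sum_{U\subseteq S}(-1)^{|S\setminus U|}P_U,\qquad\text{so that}\qquad P_T=\sum_{S\subseteq T}\Delta_S .
\end{equation}
Each $\Delta_S$ is self-adjoint, has range in $V_S$, and has norm at most $2^s$.

\begin{lemma}[Sums of subspaces]\label{lem:sums}
For each $\rho\in(0,1)$ there is an integer $M=M(s,\rho)$ with the following property. Let $T\subseteq[s]$ with $|T|\ge2$. Suppose that
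\[
r_{1/M}(\Delta_{S_1}\cdots\Delta_{S_l})\le R
\]
whenever $l\le M$ and $S_1,\dots,S_l$ are proper subsets of $T$ whose union is $T$. Then $r_\rho(\Delta_T)\le MR$.
\end{lemma}

\begin{proof}
Let $p$ be a polynomial in noncommuting variables indexed by the nonempty proper subsets of $T$, or a matrix of such polynomials. For $U\subseteq T$, let $p_U$ be its value when the variable indexed by $S$ is set to $\Delta_S$ if $S\subseteq U$, and to zero otherwise. In the alternating sum of the $p_U$, the only monomials that survive are those whose indices have union $T$. By \eqref{eq:subadd}, for any $\sigma>0$ we therefore have
\begin{equation}\label{eq:conn}
r_\sigma\Big(\sum_{U\subseteq T}(-1)^{|T\setminus U|}p_U\Big)\le C(p)R,
\end{equation}
provided that $M$ is large in terms of $p$ and $\sigma$. We use this twice, with polynomials that depend only on $s$, $T$ and $\rho$.

First, define a positive semidefinite operator $\cL_U$ on tuples $h=(h_j)_{j\in T}$ by
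\[
\langle h,\cL_Uh\rangle=\Big\|\sum_{j\in T}P_{U\setminus j}h_j\Big\|^2+\sum_{\substack{i,j\in T\\ i<j}}\|P_{U\setminus\{i,j\}}(h_i-h_j)\|^2+\sum_{j\in T}\|(I-P_{U\setminus j})h_j\|^2 .
\]
Each of the three terms is at most $s\|h\|^2$, so $\|\cL_U\|\le3s$. The entries of $\cL_U$ are
\begin{equation}\label{eq:entries}
(\cL_U)_{jj}=I+\sum_{i\ne j}P_{U\setminus\{i,j\}},\qquad(\cL_U)_{ij}=P_{U\setminus i}P_{U\setminus j}-P_{U\setminus\{i,j\}}\quad(i\ne j).
\end{equation}
For nonempty $J\subseteq T$, the projection $P_{U\setminus J}$ is the sum of the $\Delta_S$ with $S\subseteq T\setminus J$ and $S\subseteq U$. Hence $\cL_U=p_U$ for a single matrix of polynomials $p$.

We claim that $\cL_U\succeq I$ whenever $U\ne T$. Choose $i\in T\setminus U$ and put $g_j=P_{U\setminus j}h_j$. The first term of the quadratic form is at least $\|g_i\|^2+2\sum_{j\ne i}\langle g_i,g_j\rangle$. For $j\ne i$, the pair $\{i,j\}$ contributes
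\[
\|g_j-P_{U\setminus j}g_i\|^2\ge\|g_j\|^2-2\langle g_i,g_j\rangle
\]
to the second term. These bounds add up to $\sum_j\|g_j\|^2$. The third term is $\|h\|^2-\sum_j\|g_j\|^2$, and the claim follows.

Choose $k$ with $2^s(1-1/(3s))^k\le1/4$, and apply \eqref{eq:conn} to $(I-\cL_U/(3s))^k$ with $\sigma=1/4$. By the claim, the terms with $U\ne T$ have total norm at most $1/4$. Thus
\[
r_{1/2}\big((I-\cL_T/(3s))^k\big)\le C_sR .
\]
In other words, $\cL_T$ has at most $C_sR$ eigenvalues below $\kappa=3s(1-2^{-1/k})$, and $0<\kappa<1$.

Second, put $H_U=\sum_{j\in T}P_{U\setminus j}$. Because $|T|\ge2$, the range of $H_U$ is $V_U$ for every $U\subseteq T$. If $U\ne T$, one of the summands is $P_U$, so the nonzero eigenvalues of $H_U$ lie in $[1,s]$. For $U=T$, consider the map $\Gamma v=(P_{T\setminus j}v)_{j\in T}$. It is injective on $V_T$, and \eqref{eq:entries} gives $\cL_T\Gamma=\Gamma H_T$. So every nonzero eigenvalue of $H_T$ is an eigenvalue of $\cL_T$ with at least the same multiplicity. It follows that $H_T$ has at most $C_sR$ eigenvalues in $(0,\kappa)$.

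Choose $k'$ with $2^s(1-\kappa/s)^{k'}\le\rho/2$. For $U\ne T$,
\[
\big\|P_U-I+(I-H_U/s)^{k'}\big\|\le(1-\kappa/s)^{k'},
\]
and the same holds for $U=T$ after a correction of rank at most $C_sR$. Take the alternating sum over $U$. The projections sum to $\Delta_T$ and the identities cancel. Applying \eqref{eq:conn} to $(I-H_U/s)^{k'}$ with $\sigma=\rho/2$ finishes the proof.
\end{proof}

We now choose the subspaces. Let $\mathbf e_0,\dots,\mathbf e_s$ be the standard basis of $\R^{s+1}$. Fix any $\eta>0$. Given weights $\lambda(a)\in[0,1]$, let $V_j\subseteq\cH$ consist of the functions
\begin{equation}\label{eq:Vj}
a\mapsto w(\pi_j(a))\big(\lambda(a)x_j(a)\mathbf e_0+\eta\,\mathbf e_j\big),\qquad w:[d]\to\R .
\end{equation}
Taking $w$ to be the indicator of an attained value of $\pi_j$ gives a basis of $V_j$. Because $\eta>0$, these bases are jointly independent for every $\lambda$, so each $P_U$ depends continuously on $\lambda$. If $U\subseteq S$, then $P_U$ commutes with multiplication by the indicator of any $S$-cell. Hence $\Delta_S$ acts separately on each $S$-cell.

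We need two lists of parameters. Put $\rho_s=2^{-s-1}$ and, for $t=s,\dots,2$,
\[
M_t=M(s,\rho_t),\qquad\rho_{t-1}=\min\{\rho_t,\ M_t^{-2}2^{-sM_t-1}\}.
\]
These numbers depend only on $s$. Next, with $C_s$ large in terms of them, define the increasing sequences
\[
R_1=1,\qquad\Lambda_t=4^{s+1}R_t,\qquad R_{t+1}=(\Lambda_t/\gamma)^{\gamma^{-C_s}\log\log d}.
\]
Then $(s+1)\Lambda_s\le K$, for a suitable constant in \eqref{eq:K}. Let $\Theta_S$ be obtained from $\Delta_S$ by applying the function $v\mapsto\operatorname{sign}(v)\max\{|v|-\rho_{|S|},0\}$ to its eigenvalues. Thus
\begin{equation}\label{eq:theta}
\|\Delta_S-\Theta_S\|\le\rho_{|S|},\qquad\|\Theta_S\|\le2^s .
\end{equation}
On an $S$-cell $c$, let $\sigma_k$ be the nonzero eigenvalues of $\Theta_S$, with eigenfunctions $\phi_k$ orthonormal in $L^2(\nu_c;\R^{s+1})$. For $a\in c$ and $0\le i\le s$, put
\[
L_{S,i}(a)=\sum_k|\sigma_k|\,\phi_k(a)_i^2,\qquad\omega(a)=\max_{S,i}\frac{L_{S,i}(a)}{\Lambda_{|S|}} .
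\]
Up to a fixed factor, $L_{S,i}(a)$ is a diagonal entry of $|\Theta_S|$. So $\omega$ is continuous in $\lambda$. To apply Lemma~\ref{lem:count} we must prevent the eigenfunctions from concentrating on a few points, and this is the purpose of the weights.

\begin{lemma}[Flattening]\label{lem:flat}
The weights can be chosen so that $\omega\le1$ everywhere, and $\omega(a)=1$ wherever $\lambda(a)<1$.
\end{lemma}

\begin{proof}
By Brouwer's theorem, the map
\[
\lambda\mapsto\min\{1,\max\{0,\lambda+1-\omega\}\}
\]
has a fixed point in the cube of weights. At this point, $\lambda(a)<1$ implies $\omega(a)\ge1$, and $\lambda(a)>0$ implies $\omega(a)\le1$. It remains to show that $\omega(a)\le1$ when $\lambda(a)=0$.

The eigenfunctions $\phi_k$ lie in $V_S$. By \eqref{eq:Vj}, $L_{S,i}(a)=0$ if $i=0$ or $i\notin S$. Let $j\in S$, and let $b$ be the $\{j\}$-cell of $a$. The $j$th component of each $\phi_k$ is constant on $b$, and so is $L_{S,j}$. If $b$ contains a point of positive weight, the bound at that point gives $L_{S,j}(a)\le\Lambda_{|S|}$.

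Otherwise $v=1_b\mathbf e_j$ belongs to $V_j$ and is orthogonal to every other $V_i$. If $S=\{j\}$, then $v$ spans the range of $\Theta_S$ on $b$, and $L_{S,j}(a)\le1$. If $|S|\ge2$, then \eqref{eq:mobius} gives $\Delta_Sv=0$. In that case each $\phi_k$ is orthogonal to $v$, its $j$th component vanishes on $b$, and $L_{S,j}(a)=0$.
\end{proof}

Fix these weights, and write $V=V_{[s]}$ and $\Theta=\sum_S\Theta_S$.

\begin{lemma}[Approximating the projection]\label{lem:proj}
Each $\Theta_S$ has rank at most $K$ on every $S$-cell and satisfies $\Theta_S\prec KE_S$. The operator $\Theta$ is self-adjoint with range in $V$, and $\|P_{[s]}-\Theta\|\le1/2$. Moreover, $\nu\{\lambda=1\}\ge3/4$.
\end{lemma}

\begin{proof}
On an $S$-cell $c$, the kernel of $\Theta_S$ with respect to $\nu_c$ is $\sum_k\sigma_k\phi_k(a)\phi_k(a')^*$. Since $\omega\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:dom}
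\Theta_S\prec(s+1)\Lambda_{|S|}E_S .
\end{equation}
We show that $\Theta_T$ has rank at most $R_t$ on each $T$-cell, where $t=|T|$. For $t=1$ this is clear from \eqref{eq:Vj}. Let $t\ge2$ and restrict all operators to a $T$-cell. Let $S_1,\dots,S_l$ be proper subsets of $T$ with union $T$, where $l\le M_t$. Replacing one factor at a time and using \eqref{eq:theta},
\[
\|\Delta_{S_1}\cdots\Delta_{S_l}-\Theta_{S_1}\cdots\Theta_{S_l}\|\le l\,2^{sl}\rho_{t-1}\le\frac1{2M_t}.
\]
By \eqref{eq:dom}, Lemma~\ref{lem:count} applies to the second product with $\Lambda=((s+1)\Lambda_{t-1})^l$ and $\rho=1/(2M_t)$. Since $l$ and $M_t$ are bounded in terms of $s$, the choice of $R_t$ gives
\[
r_{1/M_t}(\Delta_{S_1}\cdots\Delta_{S_l})\le R_t/M_t .
\]
Lemma~\ref{lem:sums} now yields $r_{\rho_t}(\Delta_T)\le R_t$, and the left side is the rank of $\Theta_T$ on the cell.

It follows that $\E_\nu\sum_iL_{S,i}\le2^sR_{|S|}$. By Lemma~\ref{lem:flat},
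\[
\nu\{\lambda<1\}\le\E_\nu\,\omega\le\sum_S\frac{2^sR_{|S|}}{\Lambda_{|S|}}\le\frac14 .
\]
The statements about $\Theta$ follow from \eqref{eq:mobius}, \eqref{eq:theta} and $2^s\rho_s=1/2$.
\end{proof}

So far the atoms have played no role. They enter through the function
\begin{equation}\label{eq:F}
F(a)=\big(\lambda(a)f(a),\ \eta D_{\pi_1(a)},\ \dots,\ \eta D_{\pi_s(a)}\big),
\end{equation}
which we regard as an element of $\cH\otimes\R^n$. Operators on $\cH$ act on each of its $n$ coordinates. Taking $w$ in \eqref{eq:Vj} to be a row of $D$, and summing over $j$, shows that every coordinate lies in $V$.

\begin{lemma}[Local expansions]\label{lem:local}
For every family \eqref{eq:family} there are a set $G\subseteq\Omega$ with $|G|\ge d^{-\tau}|\Omega|/4$, and subspaces $\mathcal U_{S,k}\subseteq\R^n$ of dimension at most $K$, indexed by $S$ and $k\in[d]$, such that for all $a\in G$,
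\[
f(a)=\sum_Sf_S(a),\qquad f_S(a)\in\mathcal U_{S,\pi_{\min S}(a)},\qquad\sum_S\|f_S(a)\|_2^2\le8^{s+2}.
\]
\end{lemma}

\begin{proof}
Choose $\eta$ so small that $\|F\|\le2$ for every $\lambda$. By Lemma~\ref{lem:proj}, $\Theta$ is invertible on $V$, with inverse of norm at most $2$. Hence $F=\sum_S\Theta_SF'$ for some $F'$ with $\|F'\|\le4$. Let $f_S(a)\in\R^n$ be the component of index $0$ of $(\Theta_SF')(a)$. Then $\sum_Sf_S(a)=\lambda(a)f(a)$.

On an $S$-cell $c$, we have $f_S(a)=\sum_k\sigma_k\phi_k(a)_0\,v_k$, where $v_k\in\R^n$ lists the inner products of $\phi_k$ with the coordinates of $F'$ under $\nu_c$. So $f_S$ takes its values on $c$ in a subspace of dimension at most $K$. The cell is determined by $\pi_{\min S}(a)$, and this defines the spaces $\mathcal U_{S,k}$; unused ones are set to zero. Finally,
\[
\E_\nu\sum_S\|f_S(a)\|_2^2\le2^s\cdot4^s\cdot16 .
\]
Let $G$ be the set where $\lambda=1$ and $\sum_S\|f_S\|_2^2\le8^{s+2}$. By Markov's inequality and Lemma~\ref{lem:proj}, $\nu(G)\ge1/2$. Now apply \eqref{eq:transfer}.
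\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $D\ne0$ and replace $\R^n$ by its range. For each $s$-tuple of atoms, choose an orthonormal basis of its span. These basis vectors form a family \eqref{eq:family} with $|\Omega|\le sd^s$. Apply Lemma~\ref{lem:local}, append an orthonormal basis of each $\mathcal U_{S,k}$ to $B$, remove $G$ from $\Omega$, and repeat. The family is exhausted after at most $1+4d^\tau\log(sd^s)$ rounds, and each round adds at most $2^sdK$ columns.

Every member of the family now has an expansion in $B$ with at most $2^sK$ terms and coefficients of squared norm at most $8^{s+2}$. Any $f\in\Sigma_s$ is a combination of at most $s$ orthonormal members, with coefficients of $\ell_1$ norm at most $\sqrt s\,\|f\|_2$. Combining their expansions and enlarging $C_s$ proves the theorem.
\end{proof}

\section{Proofs of the Consequences}\label{sec:cons}

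\subsection{Recovery}

The passage from an $\ell_1$ bound to an error bound is a standard use of Maurey's sampling argument; compare \cite{Oli}.

\begin{lemma}[Consequence of the $B$-RIP]\label{lem:rip}
Let the columns of $B$ have norm at most one, and let $A$ obey the $B$-RIP of order $t$ with $\delta_t\le1/2$. If $u$ is feasible for $(P_B)$, then
\[
\|\hat f-Bu\|_2\le3\eps+4\|u\|_1/\sqrt t .
\]
\end{lemma}

\begin{proof}
Put $v=\hat u-u$ and $h=Bv$, so that $\|v\|_1\le2\|u\|_1$ and $\|Ah\|_2\le2\eps$. Assume $v\ne0$. Let $\tilde h$ be the average of $t$ independent random vectors, each equal to $\|v\|_1\operatorname{sign}(v_i)B_i$ with probability $|v_i|/\|v\|_1$. Then $\tilde h$ is $t$-sparse in $B$ and $\E\tilde h=h$. Therefore
\[
\tfrac12\|h\|_2^2\le\tfrac12\E\|\tilde h\|_2^2\le\E\|A\tilde h\|_2^2\le\|Ah\|_2^2+\frac{3\|v\|_1^2}{2t}.
\]
So $\|h\|_2^2\le8\eps^2+12\|u\|_1^2/t$.
\end{proof}

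We also use the following known fact \cite{BDDW,CENR}. For a fixed $B$ with $N$ columns, a Gaussian matrix with $m\ge Ct\log(2N)$ rows obeys the $B$-RIP with $\delta_t\le1/2$, with probability at least $1-2e^{-c_0m}$. Here $C$ is a numerical constant.

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Take $B$ from Theorem~\ref{thm:main}, let $N$ be its number of columns, and put $t=\lfloor m/(C\log(2N))\rfloor$. The expansion $f=Bu$ is feasible and has $\|u\|_1\le K\|f\|_2$. Apply Lemma~\ref{lem:rip}, and enlarge $K$ to absorb $\log(2N)$ and to ensure that $t\ge1$.
\end{proof}

\subsection{Unknown dictionaries}

Here we need expansions in terms of the signals themselves. They come from sampling the kernel of an approximate projection.

\begin{lemma}[Expansions in examples]\label{lem:sample}
For every family \eqref{eq:family} and $0<\delta\le1/2$, there are sets $G,\Omega_0\subseteq\Omega$ with $|G|\ge d^{-\tau}|\Omega|/4$ and $|\Omega_0|\le C_sd/\delta^2$ such that the following holds. Each $f(a)$ with $a\in G$ is within $\delta$ of a combination of the $f(a')$, $a'\in\Omega_0$, whose coefficients have $\ell_1$ norm at most $K^{\log(1/\delta)}$.
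\end{lemma}

\begin{proof}
Let $l=\lceil\log_2(32/\delta)\rceil$. Choose $\eta$ so that the last $s$ components of \eqref{eq:F} have total norm at most $2^{-l}$. Put $Q=I-(I-\Theta)^l$. By Lemma~\ref{lem:proj}, $Q$ has norm at most $2$ and rank at most $sd$, and $\|F-QF\|\le2^{1-l}$. Let $q(a,a')$ be the $(0,0)$ entry of its kernel with respect to $\nu$. Then
\[
\E_{a,a'}\,q(a,a')^2\le4sd,\qquad\E_{a'}|q(a,a')|\le(1+2^sK)^l ,
\]
where the second bound follows by expanding $Q$ and using $\Theta_S\prec KE_S$. The function
\[
g(a)=\E_{a'}\,q(a,a')\lambda(a')f(a')
\]
is within $2^{1-l}$ of the component of index $0$ of $QF$, in $L^2(\nu)$. So $\|\lambda f-g\|\le2^{2-l}\le\delta/8$.

Draw $r=\lceil256sd/\delta^2\rceil$ independent points $a_i$ from $\nu$, and put
\[
\tilde g(a)=\frac1r\sum_{i=1}^rq(a,a_i)\lambda(a_i)f(a_i).
\]
Then $\E\|\tilde g-g\|^2\le4sd/r\le(\delta/8)^2$, and so $\E\|\lambda f-\tilde g\|^2\le\delta^2/16$. Let $a$ be a further independent sample from $\nu$. The error $\|\lambda(a)f(a)-\tilde g(a)\|_2$ exceeds $\delta$ with probability at most $1/16$. The $\ell_1$ norm of the coefficients exceeds $8(1+2^sK)^l$ with probability at most $1/8$. Also $\lambda(a)<1$ with probability at most $1/4$. For some choice of $\Omega_0=\{a_1,\dots,a_r\}$, the set $G$ of points avoiding all three events has $\nu(G)\ge1/2$. Apply \eqref{eq:transfer} and enlarge $K$.
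\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blind}]
Apply Lemma~\ref{lem:sample} repeatedly to the list $f,f_1,\dots,f_N$, removing $G$ each time. This takes at most $1+4d^\tau\log(N+1)$ rounds. A member of the list that lies in none of the sets $\Omega_0$ is approximated by the other members as in \eqref{eq:approx}. So in every outcome, at most $Kd^{1+\tau}\log(2N)/\delta^2$ members fail to have such an approximation. By exchangeability, $f$ is no more likely to fail than any other member. This proves the first assertion.

Now condition on the signals and on a vector $u$ satisfying \eqref{eq:approx}. With probability at least $1-e^{-c_0m}$ we have $\|A(f-Bu)\|_2\le2\delta$, so $u$ is feasible at tolerance $\eps+2\delta$. Choose the least positive integer $t$ with $4\|u\|_1/\sqrt t\le\delta$. After enlarging $K$, the assumption on $m$ gives the $B$-RIP of order $t$ with probability at least $1-2e^{-c_0m}$. Lemma~\ref{lem:rip} then yields
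\[
\|\hat f-f\|_2\le3(\eps+2\delta)+\delta+\delta .\qedhere
\]
\end{proof}

\subsection{Codes and data structures}

\begin{proof}[Proof of Theorem~\ref{thm:ldc}]
If $D$ is complex, replace each column by its real and imaginary parts, and take the real part of each representation of $e_i$. This doubles $s$ and $d$ and halves $\alpha$. So we may assume that $D$ is real.

Let $\Omega$ consist of the pairs $a=(i,J)$, where $J$ is one of the given sets for $e_i$. Then $|\Omega|\ge\alpha dn$. Put $f(a)=e_i$, and let $\pi_1(a),\dots,\pi_s(a)$ list $J$, with repetitions if necessary. Apply Lemma~\ref{lem:local}, and let $\Pi_{S,k}$ be the projection onto $\mathcal U_{S,k}$. For $a=(i,J)\in G$, the Cauchy--Schwarz inequality gives
\[
1=\Big(\sum_S\langle e_i,f_S(a)\rangle\Big)^2\le8^{s+2}\sum_S\|\Pi_{S,\pi_{\min S}(a)}e_i\|_2^2 .
\]
By disjointness, for each $S$ the pair $(i,\pi_{\min S}(a))$ determines $a$. Summing over $G$, we obtain
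\[
\tfrac14\,d^{-\tau}\alpha dn\le|G|\le8^{s+2}\sum_S\sum_{k=1}^d\sum_{i=1}^n\|\Pi_{S,k}e_i\|_2^2\le8^{s+2}2^sdK .
\]
Hence $\alpha n\le Kd^\tau$ for every $\tau\in(0,1]$, after enlarging $K$. With $C_s$ now the constant in \eqref{eq:K}, take $\tau=(\log d)^{-1/(2C_s)}$. Then
\[
\log(\alpha n)\le2^{C_s}(\log d)^{1/2}(\log\log d)^{s-1}+(\log d)^{1-1/(2C_s)},
\]
which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
By Theorem~\ref{thm:main}, for some $K_1$ of the form \eqref{eq:K} there are at most $K_1d^{1+\tau}$ unit vectors $b$ such that each of the given vectors $f$ has $|\langle f,b\rangle|\ge1/K_1$ for one of them. Take $K\ge2K_1^3$. If a single $b$ serves $r\ge1$ of the given vectors, add these with suitable signs and take the inner product with $b$. This gives
\[
r^2/K_1^2\le r+r^2/K\le r+r^2/(2K_1^2).
\]
Thus $r\le2K_1^2$, and $N\le2K_1^3d^{1+\tau}$.
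\end{proof}

\section{Discussion}\label{sec:disc}

Theorem~\ref{thm:main} says that, at bounded sparsity, large coefficients add little to what a dictionary can express. Anything achieved by cancellation can be achieved without it, using slightly more atoms and quasi-polylogarithmically many terms. The recovery theorems and the lower bounds both come from this structure.

\subsection{Limits of the recovery results}

Theorems~\ref{thm:gauss} and~\ref{thm:main} assert that a good dictionary exists. We do not give a fast procedure for computing it from $D$. The polynomial-time statement is Theorem~\ref{thm:blind}, which requires examples from the signal distribution. Also, our error bounds do not vanish at $\eps=0$. They give any prescribed accuracy, rather than exact recovery.

\subsection{Sharper bounds}

The constants grow rapidly with $s$. For uniformly random supports in a known dictionary, the dependence on $s$ in \cite{CMS} is much better than ours. Extending Theorem~\ref{thm:pack} to $s=(\log d)^3$ with $K=d^{o(1)}$ would reach the range in which data structure lower bounds are tied to open problems on matrix rigidity \cite{DGW}.

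We do not know whether $K$ can be made independent of $d$, which would give the optimal order $\log d$ for the number of measurements. The only source of growth in the length of our expansions is the number of smoothing steps in Lemma~\ref{lem:count}. Finally, the argument depends on orthogonal projections and positivity, and it gives no bound for codes over a fixed finite field.

\end{document}
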